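# The exact minimax risk of sparse regression with correlated designs, and a posterior that attains it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic minimax risk of sparse linear regression, including its constant, for every design whose sparse eigenvalues of some order $m\gg s$ are bounded away from zero and infinity. This includes Gaussian designs with any well-conditioned covariance. The constant was previously known only for essentially uncorrelated designs. We construct a prior whose posterior contracts at the exact minimax radius, without knowledge of the sparsity $s$ and without a bound on the signal. We also show that, for autoregressive designs, every exchangeable shrinkage prior and every symmetric monotone penalty misses the constant. For Gaussian designs with decaying correlations, a polynomial-time estimator attains it.

## 1. Introduction and results

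We observe
$$y=X\beta+\xi,\qquad \xi\sim N(0,I_n),\qquad \beta\in\Theta_s=\{b\in\mathbb R^p:\|b\|_0\le s\}.$$
Write $G=X^\top X$ and $L=\log(p/s)$. In the usual scaling, with noise variance $\sigma^2$ and $G=X^\top X/n$, all estimation risks below are multiplied by $\sigma^2/n$.

### Previous results

For $G=I$, the minimax squared error is $(2+o(1))sL$ [1], and it can be attained adaptively [2]. Song [3] showed that posteriors under shrinkage priors with tail exponent near 1 come arbitrarily close to this constant. His adaptive result requires a bound on the signal. He asked for an extension to regression and conjectured that the best tail exponent depends on the eigenstructure of the design.

For isotropic Gaussian designs, Su and Candès [4] proved that $2sL$ is the sharp minimax error in probability and that SLOPE attains it. They asked what happens for correlated variables. Guo, Ghosh, Weng and Maleki [5] obtained the isotropic constant in expectation and left general fixed and random designs open.

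For correlated designs, the minimax squared error is known up to constant factors [6, 7, 8]. Posterior contraction results there also leave the constant undetermined [9, 10]. Finer risk comparisons for global–local priors have been transferred to nearly orthogonal designs [11]. For variable selection with sparse Gram matrices, Jin, Zhang and Zhang [12] found optimal Hamming rates and showed that $\ell_0$ and $\ell_1$ penalties can miss them.

### The minimax risk

Our design assumption is the sparse Riesz condition: for some $K\ge1$ and $m\le p$,
$$K^{-1}\|v\|^2\le\|Xv\|^2\le K\|v\|^2\quad\text{whenever }\|v\|_0\le m.\tag{SRC}$$
The constant $K$ is arbitrary, and $p$ may be much larger than $n$. For a nonempty set $C$ of columns, put
$$r(C)=\frac1{|C|\,\lambda_{\min}(G_{CC})}.$$
Let $N(\kappa)$ be the largest number of pairwise disjoint sets $C$ with $|C|\le s$ and $r(C)\ge\kappa$. With $\log_+=\max(\log,0)$, define
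$$\boxed{R=R(G,s)=2s\,\max_{\kappa>0}\ \kappa\log_+\frac{N(\kappa)}s.}$$
Under (SRC) with $m\ge s$, we have $2sL/K\le R\le2KsL$.

To interpret the formula, consider a signal $v$ on one of $N$ candidate clusters. It is undetectable while $\|Xv\|^2<2\log(N/s)$, whatever the size of the cluster. The ratio $r(C)$ is the worst squared error per unit of this energy and per nonzero coordinate.

**Theorem 1.** Assume (SRC) with $K$ fixed, $s\to\infty$ and $m/s\to\infty$. Then
$$\inf_{\hat\beta}\sup_{\Theta_s}\mathbb E\|\hat\beta-\beta\|^2=(1+o(1))R,\qquad
\inf_{\hat\beta}\sup_{\Theta_s}\mathbb E\|X(\hat\beta-\beta)\|^2=(2+o(1))sL.$$
Moreover, for each $\omega>0$, $\inf_{\hat\beta}\sup_{\Theta_s}\mathbb P(\|\hat\beta-\beta\|^2>(1-\omega)R)\to1$. Randomized estimators are allowed.

**Corollary 2.** Let the rows of $X$ be i.i.d. $N(0,\Sigma/n)$, with the eigenvalues of $\Sigma$ in $[1/K,K]$. If $s\to\infty$, $s/p\to0$ and $sL/n\to0$, the minimax squared error is $(1+o(1))R(\Sigma,s)$. It is attained without knowledge of $\Sigma$.

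**Examples.**

1. If the diagonal is 1 and the $s$-sparse eigenvalues are at least $1/2$, then $R=2sL$. Such correlation costs nothing to first order.
2. If $\Sigma$ is a section of a fixed Toeplitz matrix with spectrum in $[1/K,K]$, each finite set has order $p$ disjoint translates. Hence $R\sim2sL\max_k1/(k\phi_k)$, where $\phi_k$ is the infimum of the $k$-sparse eigenvalues.
3. For $\Sigma_{ij}=\rho^{|i-j|}$ with $0<\rho<1$, there is a phase transition at $\rho=1/2$:
$$R\sim 2sL\,\max\Big\{1,\frac1{2(1-\rho)}\Big\}.\tag{1}$$

### A sharp posterior

Section 3 defines a prior $\Pi_\varepsilon$ that depends only on $X$ and a number $\varepsilon$ with $1/\varepsilon\in\mathbb N$.

**Theorem 3.** For each $K$ there are $\varepsilon_0,K_1>0$ such that, for each $\varepsilon\le\varepsilon_0$, there are $A,c>0$ with the following property. If (SRC) holds, $A\le s\le m/A$ and $\beta\in\Theta_s$, then
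$$\mathbb E_\beta\,\Pi_\varepsilon\Big(\|b-\beta\|^2>(1+K_1\sqrt\varepsilon)R\ \text{ or }\ \|X(b-\beta)\|^2>(1+K_1\sqrt\varepsilon)2sL\ \Big|\ y\Big)\le e^{-csL}.$$
The same two bounds hold for the expected posterior losses, and hence for the risks of the posterior mean.

Letting $\varepsilon\to0$ slowly gives one sequence of priors that is exactly sharp throughout any given range $1\ll s\ll m$. A posterior draw is a randomized estimator, so by Theorem 1 no posterior has a smaller worst-case radius.

### The usual methods are not sharp

Call the law of $(U_1Z_1,\dots,U_pZ_p)$ an *exchangeable shrinkage prior* if the $U_j$ are i.i.d. uniform on $[0,1]$ and independent of an exchangeable vector $Z$. By Khinchine's representation, this covers every mixture of i.i.d. priors that are unimodal at zero. It includes the priors of [3], the horseshoe, and spike-and-slab priors with centred unimodal slabs, under any hyperprior. It also includes the Dirichlet–Laplace prior.

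**Theorem 4.** Let $G_{ij}=\rho^{|i-j|}$ with $0<\rho<1$, and let $s\to\infty$, $s/p\to0$. For each $\omega\in(0,1)$ there are $c>0$ and $\beta\in\Theta_s$ such that, with probability tending to one, the ball
$$\Big\{b:\|b-\beta\|^2\le(1-\omega)\frac{1+\rho}{1-\rho}\,2sL\Big\}$$
has both of the following properties:

- Its posterior mass is at most $e^{-csL}$ under every exchangeable shrinkage prior.
- It contains no minimizer of $\|y-Xb\|^2+\mathcal J(b)$, for any permutation-invariant $\mathcal J$ that is nondecreasing in each $|b_j|$.

The statement is simultaneous over priors and penalties, so it covers data-driven tuning. It applies to the Lasso, SLOPE, SCAD, MCP and best subset selection. By (1), all of these miss the minimax constant for every $\rho>0$, and by a factor of at least 3 when $\rho\ge1/2$. In particular, no choice of tail exponent extends the sharp minimaxity of [3] to these designs.

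**Theorem 5.** In Corollary 2, assume also that $\max_i\sum_j|\Sigma_{ij}|^{1/2}\le K$. For each fixed $\omega>0$ there is a randomized polynomial-time estimator, using $s$ and $K$ but not $\Sigma$, with
$$\sup_{\Theta_s}\mathbb P\big(\|\hat\beta-\beta\|^2>(1+\omega)R(\Sigma,s)\big)\to0.$$

### Borrowed ideas and notation

The correlation graph and the screening of its connected subsets come from [12]. Coding a support by its connected components appears in [13]. Our treatment of Laplace slabs follows [9]. Lemma 8 combines Maurey's random sparsification with the fingerprint idea of the container method [14]. The noise splitting in Section 7 is a standard device; see [15].

We write $v_T$ for the restriction of $v$ to $T$, and $P_T$ for the projection onto the span of the columns in $T$. Under (SRC), if $\|v\|_0,|T|,k\le m$, then
$$\|(Gv)_T\|\le K\|v\|,\quad\text{so the $k$-th largest }|(Gv)_i|\text{ is at most }K\|v\|/\sqrt k.\tag{2}$$
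For arbitrary $v$, sort the coordinates by magnitude into blocks of size $m$. The norms of all blocks after the first sum to at most $\|v\|_1/\sqrt m$. Therefore
$$\|Xv\|\le\sqrt K\Big(\|v\|+\frac{\|v\|_1}{\sqrt m}\Big),\qquad \|v\|\le\sqrt K\|Xv\|+\frac{2K\|v\|_1}{\sqrt m}.\tag{3}$$

## 2. The lower bounds in Theorem 1

Let $\kappa$ attain the maximum in $R$. Since $R\ge2sL/K$, we have $1/K\le\kappa\le K$ and $\log(N(\kappa)/s)\ge L/K^2\to\infty$. The sets counted by $N(\kappa)$ have size at most $K^2$, so at least $N(\kappa)/K^2$ of them share a size $d$. On each of these choose a unit vector $v_i$ with $\|Xv_i\|^2\le1/(d\kappa)$.

Form $t=\lfloor s/d\rfloor$ disjoint groups of $J$ such vectors, with $\log J=\log(N(\kappa)/s)+O(1)$. Fix a small $\varepsilon>0$ and put $\mu^2=2(1-2\varepsilon)d\kappa\log J$. Independently in each group, choose a uniform index $i$ and a uniform sign. Let $\beta$ be the sum of the chosen vectors $\pm\mu v_i$. Then $\beta\in\Theta_s$ and
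$$\|\beta\|^2=t\mu^2=(1-2\varepsilon+o(1))R.$$

Consider guessing the index in one group, given all signs and all other indices. After subtracting known terms, the hypotheses are $\mathbb P_i=N(a_i,I)$ with $\|a_i\|^2\le2(1-\varepsilon)\log J$. Let $\mathbb P_0=N(0,I)$. Split according to whether $d\mathbb P_i/d\mathbb P_0$ exceeds $J^{1-\varepsilon/2}$. Under $\mathbb P_i$ its logarithm is $N(\|a_i\|^2/2,\|a_i\|^2)$, so Chebyshev's inequality bounds the success probability of any guess by
$$q=J^{-\varepsilon/2}+\frac8{\varepsilon^2\log J}\to0.$$

Let $\beta'$ be a posterior draw, conditionally independent of $\beta$ given $y$. The $v_i$ have disjoint supports, so $\mathbb E|\langle\beta,\beta'\rangle|\le qt\mu^2$. The Bayes risk is therefore
$$\mathbb E\|\beta\|^2-\mathbb E\langle\beta,\beta'\rangle\ge(1-q)t\mu^2.$$

For the bound in probability, note that $\|\hat\beta-\beta\|^2\le(1-\varepsilon)t\mu^2$ implies $\langle a,\beta\rangle^2\ge\varepsilon t\mu^2$, where $a=\hat\beta/\|\hat\beta\|$. But
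$$\mathbb E\langle a,\beta\rangle^2\le\mathbb E\big\|\mathbb E[\beta\beta^\top\mid y]\big\|_F\le\big(\mathbb E\langle\beta,\beta'\rangle^2\big)^{1/2}\le\sqrt q\,t\mu^2.$$
So this event has probability at most $\sqrt q/\varepsilon\to0$.

For prediction, use $v_i=e_i/\|Xe_i\|$, $t=s$, $J=\lfloor p/s\rfloor$ and $\mu^2=2(1-\varepsilon)\log J$. The random signs give $\mathbb E\|X\beta\|^2=s\mu^2$. The posterior mean $\bar\beta$ satisfies $\mathbb E\|\bar\beta\|^2\le Kqs\mu^2$ and $\|\bar\beta\|_1=O(s\sqrt L)$. By (3), $\mathbb E\|X\bar\beta\|^2=o(sL)$, so the Bayes prediction risk is $s\mu^2-o(sL)$.

Letting $\varepsilon\downarrow0$ proves all the lower bounds. The upper bounds follow from Theorem 3. ∎

## 3. The prior

Put
$$D=\varepsilon^{-1},\quad M=\varepsilon^{-2},\quad\Lambda=\varepsilon^{-10},\quad\delta=\varepsilon^{25},\quad\Delta=\delta^{-3}.$$
Let $H(k)=k\log(ep/k)$ and $H(0)=0$. On $[0,p]$ the function $H$ is increasing and subadditive, with $H(k)\ge k$ and $\binom pk\le e^{H(k)}$.

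In Sections 3, 4 and 7, $\varepsilon$ is small in terms of $K$, and then $s$ and $m/s$ are large in terms of $K$ and $\varepsilon$. The symbols $O$ and $o$ are uniform in $X$ and $\beta$ but may depend on $K$ and $\varepsilon$. The constant $K_1$ depends only on $K$ and may change from line to line.

**Ordering the columns.** Choose a set of size at most $D$ that maximizes $r$, remove it, and repeat. Relabel the columns in order of removal, and put $c(C)=\log_+(\min C/s)\le L$.

Suppose $|C|\le D$ and $j=\min C$. Then $j$ was removed at a step $i\ge j/D$, and $C$ was available at each of the first $i$ steps. Thus $N(r(C))\ge j/D$, which gives $2r(C)c(C)\le R/s+2K\log D$. For any family of such sets with total size at most $s$, it follows that
$$\sum_C\frac{2c(C)}{\lambda_{\min}(G_{CC})}\le R+O(s).\tag{4}$$

**The graph.** Join $i\ne j$ if $|G_{ij}|>\delta$. By (2), all degrees are at most $\Delta$. The *components* of a set are those of its induced subgraph. For any set $T$,
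$$\#\{S:|S|\le k,\text{ every component of $S$ meets }T\}\le2^{|T|+\Delta k}.\tag{5}$$
Indeed, $S$ is determined by querying the membership of each vertex of $T$, and then of each neighbour of a vertex found to be in $S$.

**Hubs.** Many tiny correlations can add up to a large effect that the graph does not record. Hubs account for this.

A *hub of order* $k\in\{1,\dots,p\}$ is a pair $(k,u)$ with $u\in\mathbb Z^p$ and $\|u\|_1\le k$. It *covers* the $\min(\Delta k,p)$ indices with the largest $|(Gu)_i|$, with ties broken by index.

For a set $\mathcal U$ of hubs, let $\Gamma(\mathcal U)$ be the set of covered indices. Let $k(\mathcal U)$ and $H(\mathcal U)$ be the sums of $k$ and of $H(k)$ over its hubs. There are at most $\binom{2p+k}k\le3^ke^{H(k)}$ hubs of order $k$, so
$$\sum_{\mathcal U}e^{-3H(\mathcal U)}\le\exp\sum_{k\ge1}(3/e^2)^k\le2.\tag{6}$$

**Definition of the prior.** Call a component *uncovered* if it is disjoint from $\Gamma(\mathcal U)$. Set
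$$\operatorname{pen}(S,\mathcal U)=\sum_{C}\log_+\frac{\min C}{|S|}+\varepsilon H(|S|)+\Lambda H(\mathcal U)+\Delta\big(|S|+k(\mathcal U)\big),$$
where the sum is over the uncovered components of $S$. The prior on triples $(S,\mathcal U,b)$ with $b_{S^c}=0$ is
$$\Pi_\varepsilon(S,\mathcal U,db)\propto\exp\{-\operatorname{pen}(S,\mathcal U)-\|b\|_1\}\,db_S.$$
Thus the main logarithmic price is paid once per component instead of once per coordinate.

**Lemma 6.**
$$\sum_{S,\mathcal U}4^{|S|}\exp\{-\operatorname{pen}(S,\mathcal U)+\tfrac{3\varepsilon}4H(|S|)+(\Lambda-3)H(\mathcal U)\}\le4.$$

*Proof.* Fix $\mathcal U$ and $|S|=k\ge1$. Let $T$ be the set of minima of the uncovered components. By (5), at most $2^{k+\Delta k(\mathcal U)+\Delta k}$ sets $S$ give the same $T$. With $x=\varepsilon/4$,
$$\sum_{|T|\le k}\prod_{j\in T}\min(1,k/j)\le x^{-k}\prod_{j\le p}\big(1+x\min(1,k/j)\big)\le x^{-k}e^{xH(k)}.$$
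So the terms with this $\mathcal U$ and $k$ sum to at most
$$e^{-3H(\mathcal U)}\big(32\varepsilon^{-1}(2/e)^\Delta\big)^k\le e^{-3H(\mathcal U)}2^{-k}.$$
This bound also holds for $k=0$. Now apply (6). ∎

## 4. Proof of Theorem 3

Let $S^*=\operatorname{supp}\beta$. For a triple, write $h=b-\beta$ and $U=S\cup S^*$. Put $\ell(h)=\langle\xi,Xh\rangle-\frac12\|Xh\|^2$, so that $\mathbb Ee^{\ell(h)}=1$. The posterior density is $f/\mathcal Z$, where $\mathcal Z$ is the normalizing constant and
$$\log f=\ell(h)-\operatorname{pen}(S,\mathcal U)-\|b\|_1+\|\beta\|_1.$$
In this section $\mathbb P$ is the joint law of the noise and a posterior draw.

### 4.1 Localization

Take any triple with $|S|\le m$. Integrating over $b+[-\frac12,\frac12]^S$ and applying Jensen's inequality gives
$$\log\mathcal Z\ge\ell(h)-\operatorname{pen}(S,\mathcal U)-\|h\|_1-K|S|.\tag{7}$$
The triple $(S^*,\emptyset,\beta)$ shows that $\log\mathcal Z\ge-2sL$.

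Let $W=\max_T\{\|P_T\xi\|^2-12H(|T|)\}\ge0$. Since $\mathbb Ee^{\|P_T\xi\|^2/4}\le2^{|T|/2}$, summing over $T$ gives $\mathbb Ee^{W/4}\le2$.

Put $a=\varepsilon/24$ and $\theta=1-a$. For $v$ supported on $T$,
$$\ell(v)-\ell(\theta v)=a\langle\xi,Xv\rangle-\big(a-\tfrac{a^2}2\big)\|Xv\|^2\le\tfrac a2\|P_T\xi\|^2-\tfrac a4\|Xv\|^2.$$
Consequently
$$\ell(v)\le\ell(\theta v)+\tfrac\varepsilon4H(|T|)+W-\tfrac\varepsilon{96}\|Xv\|^2.\tag{8}$$
Also, by (3),
$$\|\beta\|_1-\|b\|_1\le2\sqrt s\|h\|-\|h\|_1\le\tfrac\varepsilon{192}\|Xh\|^2-\tfrac34\|h\|_1+O(s).\tag{9}$$

For fixed $x\in\mathbb R^p$, define
$$Z_x=\sum_{S,\mathcal U}\int\exp\Big\{\ell(\theta(b-x))-\tfrac12\|b-x\|_1-\operatorname{pen}(S,\mathcal U)+\tfrac{3\varepsilon}4H(|S|)+(\Lambda-3)H(\mathcal U)\Big\}db_S.$$
Lemma 6 gives $\mathbb EZ_x\le4$. Let
$$\Psi=\tfrac\varepsilon2H(|S|)+(\Lambda-3)H(\mathcal U)+\tfrac\varepsilon{192}\|Xh\|^2+\tfrac14\|h\|_1.$$
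By (8) with $T=U$, and by (9), the posterior mean of $e^\Psi$ is at most $e^{3sL+W}Z_\beta$. Applying Markov's inequality to $e^{W/4}$, $Z_\beta$ and $e^\Psi$ yields
$$\mathbb P(\Psi>3sL+3t)\le7e^{-t/4},\qquad t>0.\tag{10}$$

Call a triple *admissible* if
$$|U|\le Ms,\qquad\|h\|^2\le MsL,\qquad H(\mathcal U)\le2\varepsilon^9sL.$$
Call it *local* if in addition $H(\mathcal U)\le\varepsilon^9sL$. If $\Psi\le6sL$, then $|S|\le13s/\varepsilon$, so (SRC) applies to $h$ and the triple is local. A posterior draw is therefore local with probability at least $1-7e^{-sL/4}$.

Admissible triples satisfy $k(\mathcal U)\le s$ and $\|h\|_1\le Ms\sqrt L=o(sL)$. They also satisfy $\operatorname{pen}=\operatorname{pen}^\circ+O(s)$, where
$$\operatorname{pen}^\circ(S,\mathcal U)=\sum_{C\text{ uncovered}}c(C)+\varepsilon L|S|+\Lambda H(\mathcal U).$$
Define the noiseless objective
$$\Phi(S,\mathcal U,b)=\tfrac12\|Xh\|^2+\operatorname{pen}^\circ(S,\mathcal U),$$
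and let $\Phi^*$ be its minimum over admissible triples.

### 4.2 Near-minimizers of the noiseless objective

**Proposition 7.** For every local triple there is $w$ supported on $S^*$ with $\|w\|^2\le R+O(s)$, $\|Xw\|^2\le(2+\varepsilon)sL$, and
$$\Phi(S,\mathcal U,b)-\Phi^*\ge\tfrac12\|X(h-w)\|^2-5\varepsilon sL.$$

For $w,v$ supported on $U$, let $B(w,v)=\sum w_iG_{ij}v_j$, summed over pairs $i,j$ in different components of $U$. The next lemma shows that when this interaction is large, a very cheap hub covers many of the coordinates involved.

**Lemma 8.** Let $|U|\le Ms$. Let $Q$ be a union of components of $U$, each of size at most $D$, with $|Q|\le s$. Suppose that $|B(w,v)|>\varepsilon sL$ for some $w,v$ with
$$\operatorname{supp}w\subset Q,\quad\|w\|_\infty^2\le2KL,\quad\operatorname{supp}v\subset U,\quad\|v\|^2\le MsL.\tag{11}$$
Then some hub of order $k=\lceil4\varepsilon^{19}s\rceil$ covers at least $\varepsilon^7s$ elements of $Q$.

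*Proof.* For $i\in U$, let $g_i=\sum_jG_{ij}v_j$, summed over $j$ outside the component of $i$. Both $G_{UU}$ and its block-diagonal part are positive semidefinite with norm at most $K$. Hence $\|g\|\le K\|v\|$.

The hypothesis gives $\sum_{i\in Q}|g_i|\ge2\varepsilon^2s\sqrt L$. Thus $I=\{i\in Q:|g_i|\ge\varepsilon^2\sqrt L\}$ satisfies $\sum_{i\in I}|g_i|\ge\varepsilon^2s\sqrt L$. By Cauchy–Schwarz,
$$|I|\ge\varepsilon^6s/K^2\ge2\varepsilon^7s.$$

Let $x=\varepsilon^{21}v/\sqrt L$. Both $\|x\|_1$ and $\|x\|^2$ are at most $\varepsilon^{19}s$. Round each $x_j$ independently to an adjacent integer $u_j$ with mean $x_j$. Then $\mathbb E|u_j|=|x_j|$ and $\mathbb Eu_j^2\le x_j^2+|x_j|$. By Markov's inequality, with probability at least $1/2$,
$$\|u\|_1\le k\quad\text{and}\quad\|u\|^2\le2k.\tag{12}$$

For $i\in I$, let $Y_i=\sum_jG_{ij}u_j$, again summed outside the component of $i$. Let $\sigma_i^2$ be its variance. We have $|\mathbb EY_i|\ge\varepsilon^{23}$, and the centred summands are independent and bounded by $\delta$.

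- If $\sigma_i\le\varepsilon^{24}$, Chebyshev's inequality gives $\mathbb P(|Y_i|\le\delta)\le4\varepsilon^2$.
- If $\sigma_i>\varepsilon^{24}$, the Berry–Esseen theorem puts the distribution function of $Y_i$ within $\delta/\sigma_i$ of the matching Gaussian one. Hence $\mathbb P(|Y_i|\le\delta)\le3\delta/\sigma_i\le3\varepsilon$.

We have $(Gu)_i=Y_i$ unless $u$ is nonzero on the component of $i$. The expected number of such exceptional $i\in Q$ is at most $D\|x\|_1\le\varepsilon|I|$. So the expected number of $i\in I$ with $|(Gu)_i|\le\delta$ is at most $4\varepsilon|I|$.

Some $u$ therefore satisfies (12) and has $|(Gu)_i|>\delta$ on at least half of $I$. By (2), the $\Delta k$-th largest $|(Gu)_i|$ is at most $K\sqrt{2/\Delta}\le\delta$. Thus $(k,u)$ covers all these indices. ∎

*Proof of Proposition 7.* Start with $Q$ equal to the union of the components of $U$ that are disjoint from $S$ and have size at most $D$. Then $Q\subset S^*$. While the hypothesis of Lemma 8 holds, add the resulting hub and delete from $Q$ every component that meets its covered set.

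This process stops after at most $\varepsilon^{-7}$ rounds. The enlarged hub set $\mathcal U'$ satisfies
$$H(\mathcal U')-H(\mathcal U)\le\varepsilon^{-7}\cdot6\varepsilon^{19}sL\le\varepsilon^{11}sL.$$
For the final $Q$, we have $|B(w,v)|\le\varepsilon sL$ for all pairs satisfying (11).

Call a component $C\subset Q$ *weak* if $\|Xh_C\|^2\le2c(C)$, and *strong* otherwise. Define $w$ on $Q$ by $w_C=a_Ch_C$. For weak $C$ take $a_C=1$. For strong $C$ choose $a_C\in[0,1)$ with $\|Xw_C\|^2=2c(C)$. Then $\|w\|_\infty^2\le2KL$ and $\|w\|\le\|h\|$, and (4) gives $\|w\|^2\le R+O(s)$.

Let $E=\sum_C\|Xw_C\|^2\le2sL$. The bound on $B(w,w)$ gives $\|Xw\|^2\le E+\varepsilon sL$. Using the bound on $B(w,h)$ as well,
$$\|X(h-w)\|^2\le\|Xh\|^2-\sum_C(2a_C-a_C^2)\|Xh_C\|^2+3\varepsilon sL\le\|Xh\|^2-E+3\varepsilon sL.\tag{13}$$

Let $V$ be the union of the weak components, and put $S'=U\setminus V$. The triple $(S',\mathcal U',\beta_{S'})$ is admissible. Its error is $-\beta_V=w_V$, and
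$$\|Xw_V\|^2\le\sum_{C\text{ weak}}\|Xw_C\|^2+\varepsilon sL.$$
Each component $C$ of $S'$ left uncovered by $\mathcal U'$ is of one of three kinds.

1. It contains a component $C'$ of $S$. Then $C'$ is uncovered by $\mathcal U$, and $c(C)\le c(C')$.
2. It is disjoint from $S$ and larger than $D$. There are at most $\varepsilon s$ of these, each with $c(C)\le L$.
3. It is strong, so $c(C)=\frac12\|Xw_C\|^2$.

Finally, $|S'|\le|S|+s$, and the new hubs add at most $\varepsilon sL$ to $\Lambda H(\mathcal U)$. Therefore
$$\Phi^*\le\operatorname{pen}^\circ(S,\mathcal U)+\tfrac12E+\tfrac72\varepsilon sL.$$
Together with (13), this proves the proposition. ∎

### 4.3 Separating the false discoveries

We next split $h$ into two nearly orthogonal parts. The first has too few possible supports to fit the noise. The second is disjoint from the true support.

**Lemma 9.** There is a deterministic family $\mathcal F$ of at most $e^{4\varepsilon^9sL}$ pairs $(\mathcal U,F)$, all with $|F|\le Ms$, with the following property. For every local triple there is a union $F$ of components of $U$, containing $S^*$ and $U\cap\Gamma(\mathcal U)$, such that $(\mathcal U,F)\in\mathcal F$ and
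$$|\langle Xh_F,Xh_{U\setminus F}\rangle|\le\varepsilon^3sL.$$

*Proof.* Put $\gamma=\varepsilon^6$. For each set $F$, fix a $\gamma$-net of the unit ball of $\mathbb R^F$ with at most $(3/\gamma)^{|F|}$ points.

Let $F_0$ be the union of the components of $U$ that meet $S^*\cup\Gamma(\mathcal U)$. Given $F_t$, choose $v_t$ in its net with $\big\|h_{F_t}-\|h\|v_t\big\|\le\gamma\|h\|$. Let $T_t$ consist of the $Ms/\gamma^2$ indices with the largest $|(Gv_t)_i|$. Obtain $F_{t+1}$ by adding to $F_t$ the components of $U$ that meet $T_t$.

The increments are disjoint, so $\|h_{F_{t+1}\setminus F_t}\|\le\gamma\|h\|$ for some $t<\gamma^{-2}$. Take $F=F_t$. The set $U\setminus F_{t+1}$ avoids $T_t$, so (2) gives $\|(Gv_t)_{U\setminus F_{t+1}}\|\le K\gamma$. The increment, the net error and this last term each contribute at most $K\gamma\|h\|^2$ to the inner product. The total is at most $3K\varepsilon^4sL\le\varepsilon^3sL$.

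It remains to count. By (6), there are at most $2e^{3\varepsilon^9sL}$ choices of $\mathcal U$. Given $\mathcal U$, (5) allows $e^{O(s)}$ choices of $F_0$. Given $F_t$, there are $e^{O(s)}$ choices of $v_t$, and then $e^{O(s)}$ choices of $F_{t+1}$ by (5) with $T=F_t\cup T_t$. The number of steps is $O(1)$. ∎

### 4.4 Completion of the proof

Fix a triple attaining $\Phi^*$, and let $U^*$ be its set $U$. Let $\Omega$ be the event on which:

- $\|P_F\xi\|^2\le24\varepsilon^9sL$ for $F=U^*$ and for all $F$ occurring in $\mathcal F$;
- $W\le\varepsilon^3sL$ and $Z_0\le e^{\varepsilon^3sL}$.

The moment bounds in Section 4.1 and a union bound give $\mathbb P(\Omega^c)\le e^{-csL}$ for some $c>0$. On $\Omega$, we have $|\langle\xi,Xv\rangle|\le\varepsilon^3sL$ whenever $v$ is supported on one of these sets and $\|v\|^2\le MsL$. In particular, (7) gives
$$\log\mathcal Z\ge-\Phi^*-2\varepsilon^3sL.\tag{14}$$

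For a local triple, take $F$ from Lemma 9. Put
$$S_1=S\cap F,\quad S_2=S\setminus F,\quad h_1=h_F=b_{S_1}-\beta,\quad h_2=b_{S_2}.$$
The triple $(S_1,\mathcal U,b_{S_1})$ is local. Write $\Phi_1\ge\Phi^*$ for its objective. No edge joins $S_1$ to $S_2$, and $S_2$ is disjoint from $\Gamma(\mathcal U)$. Hence
$$\operatorname{pen}(S,\mathcal U)=\operatorname{pen}^\circ(S_1,\mathcal U)+\operatorname{pen}(S_2,\emptyset)+O(s).$$

Call the triple *good* if $\Phi_1-\Phi^*\le\varepsilon sL$ and $\|Xh_2\|^2\le\varepsilon sL$. For a good triple, Proposition 7 applied to $(S_1,\mathcal U,b_{S_1})$ gives $w$ with $\|X(h-w)\|\le5\sqrt{\varepsilon sL}$. Thus
$$\|h\|\le\sqrt{R+O(s)}+5\sqrt{K\varepsilon sL},\qquad\|Xh\|\le\sqrt{(2+\varepsilon)sL}+5\sqrt{\varepsilon sL}.$$
Since $R\ge2sL/K$, these are the bounds of the theorem.

For a local triple that is not good,
$$\Phi_1+\tfrac\varepsilon{96}\|Xh_2\|^2\ge\Phi^*+\tfrac{\varepsilon^2}{96}sL.$$
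Use $\ell(h)=\ell(h_1)+\ell(h_2)-\langle Xh_1,Xh_2\rangle$, apply (8) to $h_2$, and recall that $\|h\|_1=o(sL)$. On $\Omega$ this gives
$$\begin{aligned}\log f\le{}&-\Phi^*-\tfrac{\varepsilon^2}{96}sL+4\varepsilon^3sL-\tfrac12\|h_1\|_1\\&+\Big[\ell(\theta h_2)-\operatorname{pen}(S_2,\emptyset)+\tfrac\varepsilon4H(|S_2|)-\tfrac12\|h_2\|_1\Big].\end{aligned}$$
Summing and integrating the exponential of the bracket over $(S_2,h_2)$ gives at most $Z_0$. Summing over $(\mathcal U,F)$ and $S_1\subset F$, and integrating over $b_{S_1}$, gives a factor of at most $|\mathcal F|\,8^{Ms}\le e^{\varepsilon^3sL}$. By (14), the posterior mass of these triples on $\Omega$ is at most
$$\exp\{-(\varepsilon^2/96-8\varepsilon^3)sL\}\le e^{-\varepsilon^3sL}.$$

This proves the contraction statement. Finally, (10) gives $\mathbb E\|h\|_1^4=O((sL)^4)$, and both losses are at most $K\|h\|_1^2$. By Cauchy–Schwarz, the exceptional event contributes $o(1)$ to their expectations. This proves Theorem 3. Letting $\varepsilon\downarrow0$ completes the proof of Theorem 1. ∎

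## 5. Gaussian and autoregressive designs

*Proof of Corollary 2.* Choose $m\le p$ with $m/s\to\infty$ and $H(m)/n\to0$. The singular values of an $n\times m$ standard Gaussian matrix lie within $\sqrt m+t$ of $\sqrt n$ with probability at least $1-2e^{-t^2/2}$. Take $t^2=4H(m)$ and a union bound over supports. With probability tending to one,
$$v^\top Gv=(1+o(1))\,v^\top\Sigma v\quad\text{uniformly over }\|v\|_0\le m.\tag{15}$$
On this event (SRC) holds with $2K$. Each $r(C)$ changes by a uniform factor $1+o(1)$, so $R(G,s)\sim R(\Sigma,s)$.

For the lower bound, build the prior of Section 2 from $\Sigma$ and condition on $X$. The slack between $1-2\varepsilon$ and $1-\varepsilon$ absorbs the error in (15).

For the upper bound, use the posterior mean when (SRC) holds with $2K$, and least squares over $\Theta_s$ otherwise. In the first case the conditional risk is always $O(sL)$, and under (15) it is at most $(1+K_1\sqrt\varepsilon+o(1))R(\Sigma,s)$.

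In the second case the loss is at most $4Y\max_{|T|=2s}\|P_T\xi\|^2$, where $Y=\max_{|T|=2s}\|G_{TT}^{-1}\|$. The conditional risk is thus $O(YsL)$. This case has probability $o(1)$, so it suffices to show that $\mathbb EY^2=O(1)$.

For a unit vector $v$, the ratio $n\,v^\top\Sigma_{TT}^{-1}v/v^\top G_{TT}^{-1}v$ has law $\chi^2_{n-2s+1}$. With $q=\lfloor n/8\rfloor$, this gives $\mathbb E(v^\top G_{TT}^{-1}v)^q\le(2K)^q$. Taking a $1/4$-net of each sphere,
$$\mathbb EY^q\le\binom p{2s}9^{2s}(4K)^q.$$
Hence $(\mathbb EY^q)^{1/q}=O(1)$, as required. ∎

*Proof of (1).* We minimize $|C|\lambda_{\min}(\Sigma_{CC})$. Singletons give 1, and the best pair gives $2(1-\rho)$. All eigenvalues are at least $(1-\rho)/(1+\rho)$, so sets of size at least 4 give more than $2(1-\rho)$.

For a triple, the inverse covariance is tridiagonal, and the absolute values of its entries increase with the two successive correlations. Its norm is therefore largest for consecutive indices, where it equals
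$$\frac{2+\rho^2+\rho\sqrt{8+\rho^2}}{2(1-\rho^2)}\le\frac3{2(1-\rho)}.$$
So triples also give at least $2(1-\rho)$. ∎

## 6. Proof of Theorem 4

We show that any accurate $b$ gains likelihood when its entries are shrunk and moved to locations where the noise is large. An exchangeable shrinkage prior charges almost nothing for this move.

Let $\lambda=(1-\rho)/(1+\rho)$, so that $\lambda I\preceq G\preceq\lambda^{-1}I$. Fix a small $\varepsilon>0$ and put
$$t=(1-\varepsilon)\sqrt{2L},\qquad\mu=(1-2\varepsilon)\sqrt{2L/\lambda},\qquad\beta_j=(-1)^j\mu\,\mathbf 1_{j\le s}.$$
Summing geometric series gives $\|G\beta-\lambda\beta\|=O(\mu)$. It suffices to treat the ball
$$\mathcal E=\{b:\|b-\beta\|^2\le(1-\varepsilon)s\mu^2\}.$$
On $\mathcal E$ we have $\|b\|^2=O(sL)$ and $\sum_{j\le s}|b_j|\ge\varepsilon s\mu/2$. With $z=X^\top\xi$, the log-likelihood is $\mathcal L(b)=\langle z+G\beta,b\rangle-\frac12b^\top Gb$.

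**Noise locations.** Let $d=\lceil L\rceil$, and let $\psi$ be the tent function of height 1 on $[t,t+2]$. Put $Y=\sum_k\psi(z_k)$, summed over the multiples of $d$ in $(2s,p]$. Then
$$\mathbb EY=(p/d)\,e^{-t^2/2+O(\sqrt L)}\ge se^{\varepsilon L}.$$
The Gaussian Poincaré inequality gives
$$\operatorname{Var}Y\le\|G\|\sum_k\mathbb P(z_k\ge t)\le e^{O(\sqrt L)}\,\mathbb EY.$$
The same holds for $-z$. So, with probability tending to one, these multiples of $d$ contain $d$ disjoint groups, each consisting of $2s$ indices with $z_k\in[t,t+2]$ and $2s$ indices with $-z_k\in[t,t+2]$. Also $\sum_{j\le2s}z_j^2\le s\sqrt L$ with probability tending to one. Fix such a $z$.

**The move.** Let $b\in\mathcal E$. Since $\sum_{i<j}(j-i)\rho^{j-i}|b_ib_j|=O(sL)$, averaging gives an initial interval $J$ with $s<|J|\le2s$ and $|b_J^\top Gb_{J^c}|=O(L)$. Averaging again gives a group $I$ with
$$\|b_I\|^2+\|(G(b_{J^c}-\beta))_I\|^2=O(s).$$

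For $j\in J$, let $k_j$ be the $j$-th index of $I$ at which $z$ has the sign of $b_j$, counting zero as positive. Let $\mathcal T$ swap each $j\in J$ with $k_j$ and then multiply coordinate $k_j$ by $\sqrt\lambda$. Thus
$$\mathcal Tb=b_{J^c}+v+v',\qquad v=\sqrt\lambda\sum_{j\in J}b_je_{k_j}.$$
Here $v'$ is supported on $J\cup I$ and $\|v'\|^2=O(s)$, so it changes $\mathcal L$ by $o(sL)$. Since $\|G_{II}-\mathrm{Id}\|=o(1)$,
$$\begin{aligned}\mathcal L(b)-\mathcal L(b_{J^c})&\le\lambda\mu\|b_J\|_1-\tfrac\lambda2\|b_J\|^2+o(sL),\\
\mathcal L(\mathcal Tb)-\mathcal L(b_{J^c})&\ge t\sqrt\lambda\|b_J\|_1-\tfrac\lambda2\|b_J\|^2-o(sL).\end{aligned}$$
Subtracting, and using $\|b_J\|_1\ge\varepsilon s\mu/2$, gives
$$\mathcal L(\mathcal Tb)-\mathcal L(b)\ge\varepsilon^2sL/2.$$

**Conclusion.** The move does not increase $\mathcal J$, so $b$ is not a penalized minimizer.

For the posterior, at most $sd\,4^s$ linear maps $\mathcal T$ occur. The law of $\sqrt\lambda\,U_j$ is at most $\lambda^{-1/2}$ times that of $U_j$. Hence the image of an exchangeable shrinkage prior $\Pi$ under each $\mathcal T$ is at most $\lambda^{-s}\Pi$. It follows that
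$$\int_{\mathcal E}e^{\mathcal L}d\Pi\le e^{-\varepsilon^2sL/2}\sum_{\mathcal T}\int e^{\mathcal L(\mathcal Tb)}\Pi(db)\le sd\,(4/\lambda)^se^{-\varepsilon^2sL/2}\int e^{\mathcal L}d\Pi.$$
The prefactor is at most $e^{-csL}$ for some $c>0$. ∎

## 7. Proof of Theorem 5

Condition on $X$ satisfying (15), and enlarge $K$ so that (SRC) holds. Use the ordering and graph of Section 3, which take polynomial time for fixed $\varepsilon$.

Non-edges have $|\Sigma_{ij}|\le2\delta$, so these entries have absolute row sums at most $K\sqrt{2\delta}$. Together with (15), this gives the following property.

$(\ast)$ If a set $T$ with $|T|\le m$ is split into parts with no edges between them, the off-block-diagonal part of $G_{TT}$ has norm at most $\varepsilon$.

**The estimator.** Draw $\xi'\sim N(0,I_n)$ and put $y_1=y+\varepsilon\xi'$ and $y_2=y-\xi'/\varepsilon$. Their noise vectors $\xi_1,\xi_2$ are independent.

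1. Minimize $\frac12\|y_1-Xb\|^2+\tau\|b\|_1$ with $\tau=6\sqrt{KL}$. Keep the $s$ largest entries to get $\tilde b$.
2. Flag each connected set $C$ with $|C|\le D$ and $\|P_C(y_1-X\tilde b)\|>\sqrt{2c(C)}+4\varepsilon\sqrt L$.
3. Let $A_t$ be the set of vertices within distance $t$ of $\operatorname{supp}\tilde b$ or of a flagged set. Let $b^t$ be the least squares fit of $y_2$ on $A_t$.
4. Output the average of $b^1,\dots,b^D$.

The bounds below hold with probability tending to one, uniformly over $\Theta_s$.

**The pilot.** The sum $\sum_j(|(X^\top\xi_1)_j|-\tau/2)_+^2$ has mean $o(s)$. When it is at most $s$, the basic inequality for the Lasso error $h$ gives $\|Xh\|^2+\tau\|h\|_1\le6\tau\sqrt s\|h\|$. By (3), $\|h\|^2\le K_1sL$. Truncation at most doubles the error, so $g=\beta-\tilde b$ satisfies $\|g\|^2\le K_1sL$.

**The sets $A_t$ have size $O(s)$.** Gaussian concentration gives
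$$\mathbb P\big(\|P_C\xi_1\|>\sqrt{2c(C)}+3\varepsilon\sqrt L\big)\le e^{-c(C)-\varepsilon^2L/8}.$$
By (5), each index is the minimum of $O(1)$ candidate sets. So the expected number of these exceedances is $O(H(s)e^{-\varepsilon^2L/8})=o(s)$.

Every other flagged set contains an index with $|(Gg)_i|\ge\varepsilon\sqrt{L/(KD)}$. By (2), there are $O(s)$ such indices. Degrees are bounded, so $|A_{D+1}|=O(s)$.

**The error.** Fix $t$. Put $V=S^*\setminus A_{t+1}$, $w=\beta_V$ and $g^t=g_{A_{t+1}\setminus A_t}$, so that $\beta_{A_t^c}=w+g^t$. By independence, the noise term in $b^t$ has conditional mean square $O(s)$. No edge joins $A_t$ to $V$, so $(\ast)$ gives
$$\|b^t-\beta\|\le\|w\|+K_1\big(\|g^t\|+\varepsilon\sqrt{sL}\big).$$

Let $G^\circ$ be the block-diagonal part of $G_{VV}$ over the components of $V$, and let $\zeta=X_V^\top(y_1-X\tilde b)$. Using $(\ast)$ and $\mathbb E\|X_{S^*}^\top\xi_1\|^2=O(s)$,
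$$\|w-(G^\circ)^{-1}\zeta\|\le K_1\big(\|g^t\|+\varepsilon\sqrt{sL}\big).$$
No subset of $V$ is flagged. Hence every connected $C\subset V$ with $|C|\le D$ satisfies
$$\zeta_C^\top G_{CC}^{-1}\zeta_C\le\big(\sqrt{2c(C)}+4\varepsilon\sqrt L\big)^2.$$
By (4), the components of size at most $D$ contribute at most $\sqrt{R+O(s)}+4\varepsilon\sqrt{KsL}$ to $\|(G^\circ)^{-1}\zeta\|$.

A larger component $C$ is a union of at most $3|C|/D$ connected sets of size at most $D$: walk around a spanning tree and cut the walk into pieces. On each piece, $\zeta$ has squared norm at most $3KL$. So the larger components contribute at most $K_1\sqrt{\varepsilon sL}$.

Finally, the $g^t$ have disjoint supports, so $D^{-1}\sum_t\|g^t\|\le\sqrt\varepsilon\|g\|$. Averaging over $t$ gives
$$\|\hat\beta-\beta\|\le\sqrt R+K_1\sqrt{\varepsilon sL}.$$
Taking $\varepsilon$ small proves the theorem. ∎

## 8. Scope

The results assume Gaussian noise of known variance and $s\to\infty$. They do not cover unbounded sparse condition numbers or Gaussian designs with $n\asymp sL$. The constants in the construction are very large, and we make no claim that the posterior can be sampled efficiently. It remains open whether $R$ can be attained in polynomial time under (SRC) alone.
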